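\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{alphcor}[alphtheorem]{Corollary}
\newtheorem*{mainagain}{Theorem A}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[A coarse Kuratowski theorem]{A coarse Kuratowski theorem \\ for graphs of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a graph of polynomial growth is quasi-isometric to a planar graph if and only if neither $K_5$ nor $K_{3,3}$ is an asymptotic minor of it. This proves the coarse Kuratowski conjecture of Georgakopoulos and Papasoglu for such graphs. We also prove it for all finite graphs, up to a polylogarithmic factor.
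\end{abstract}

\maketitle

\section*{Introduction}

A basic problem of coarse graph theory is to recognise the graphs which are quasi-isometric to planar graphs. Much is known in the presence of symmetry. MacManus proved that a locally finite, quasi-transitive graph of this kind is quasi-isometric to a planar Cayley graph \cite{M1}, and that among quasi-transitive graphs a quasi-isometry to any minor-excluded graph suffices \cite{M3}. He also showed that a finitely presented group is virtually planar once it excludes an asymptotic minor \cite{M2}.

For general graphs, Georgakopoulos and Papasoglu conjectured that Kuratowski's theorem holds at large scales: a graph with no $K$-fat $K_5$ or $K_{3,3}$ minor should be quasi-isometric to a planar graph, with constants depending only on $K$ \cite{GP}. The analogous statement is true for the excluded minors $K_{2,3}$ \cite{CDNRV,FP}, $K_4$ \cite{AJKW} and $K_{2,t}$ \cite{ADG1}. It is false in general \cite{DHIM}, and already for $K_6$, $K_{4,4}$ and the octahedron \cite{ADG2}. To our knowledge the Kuratowski case has remained open. We prove the following.

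\begin{alphtheorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for all integers $K\ge1$ and $k\ge2$. Let $X$ be a connected graph in which every ball of radius $k^CK$ has at most $2^k$ vertices. Suppose $X$ contains neither $K_5$ nor $K_{3,3}$ as a $K$-fat minor. Then $X$ is $k^CK$-quasi-isometric to a planar graph.
\end{alphtheorem}

Asymptotic minors are invariant under quasi-isometry \cite{GP}, so suitable choices of $k$ give two consequences.

\begin{alphcor}
Let $X$ be a connected graph.
\begin{enumerate}
\item Suppose the $r$-balls of $X$ have uniformly polynomial size, or just size $2^{o(r^{1/C})}$. Then $X$ is quasi-isometric to a planar graph if and only if neither $K_5$ nor $K_{3,3}$ is an asymptotic minor of $X$.
\item Suppose $X$ has $n$ vertices and no $K$-fat $K_5$ or $K_{3,3}$ minor. Then $X$ is $O(K\log^C n)$-quasi-isometric to a planar graph.
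\end{enumerate}
\end{alphcor}

The second statement has no hypothesis on degrees or growth. We do not know how to remove the logarithms, so the full conjecture is not settled here. See Remark~\ref{rmk:growth}.

\medskip

The proof passes through a large-scale form of the mod 2 planarity obstruction of van Kampen and Tutte \cite{vK,T}. We first show that boundedly many walks in $X$ can always be traced inside one fat minor, which is planar. Next we cut an arbitrary obstruction into obstructions carried by boundedly many walks, and deduce that it vanishes. This is a coarse counterpart of van der Holst's decomposition of 2-cycles \cite{vdH}. Finally we turn the resulting algebraic data into a drawing of $X$ in which only nearby objects meet, by cutting along paths as in the planarity test of Auslander and Parter \cite{AP} and the redrawing arguments of \cite{PSS}. The following theorem then finishes the proof.

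\begin{theorem}[Davies \cite{D}; Chang--Conroy--Tan--Zheng \cite{CCTZ}]\label{thm:string}
Every finite connected string graph is quasi-isometric to a planar graph, with absolute constants.
\end{theorem}

Here a \emph{string graph} is an intersection graph of connected subgraphs of a plane graph.

\subsection*{Conventions}
An \emph{$s$-fat model} of a graph $\Delta$ in $X$ consists of a connected \emph{branch set} for each vertex and, for each edge, a path joining the corresponding branch sets. Any two of these \emph{parts} must be more than $s$ apart, unless they are an edge and one of its ends. If such a model exists then $\Delta$, and hence every minor of $\Delta$, is an \emph{$s$-fat minor} of $X$. An \emph{asymptotic minor} is an $s$-fat minor for all $s$.

Throughout, $X$, $K$ and $k$ are as in Theorem~\ref{thm:main}. A quantity is \emph{bounded} if it is at most $k^cK$ for an absolute constant $c$. We choose $C$ last, so that all balls of bounded radius which we meet have at most $2^k$ vertices.

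Chains have coefficients in $\mathbf F_2$, and we regard walks as chains. A \emph{cycle} is a chain with zero boundary. Two subgraphs \emph{touch} if they are at distance at most $1$.

\section{Walks and fat minors}

Call a path \emph{$s$-taut} if any two of its vertices at distance $t\le s$ are at most $2t$ apart along the path.

\begin{lemma}\label{lem:taut}
Let $Y$ be a graph whose balls of radius $6ks$ have at most $2^k$ vertices. The ends of any path $Q$ in $Y$ are joined by an $s$-taut path lying within $15ks$ of $Q$.
\end{lemma}

\begin{proof}
While two vertices $u,v$ at distance $t\le s$ are more than $2t$ apart along the path, replace the subpath between them by a geodesic and erase loops. This ends with an $s$-taut path $P$.

Fix $x\in P$ and give each vertex $y$ the weight $\theta^{d(x,y)}$, where $\theta=2^{-1/(3s)}$. A step deletes the $2t$ vertices following $u$, each of weight at least $\theta^{d(x,u)+2t}$. It adds fewer than $t$ vertices, each of weight at most $\theta^{d(x,u)-t}$. So the total weight never increases, and $Q$ has weight at least $1$. Balls of radius $3s(j+1)$ have at most $2^{k+(j+1)/2}$ vertices. If $d(x,Q)\ge15ks$ then $Q$ has weight at most $\sum_{j\ge5k}2^{k+(j+1)/2-j}<1$, a contradiction.
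\end{proof}

\begin{lemma}\label{lem:skeleton}
For every $N$ there is $a=a(N)$ such that the following holds. Let $s$ be bounded and put $r_0=aks$. Let $S_1,\dots,S_l\subset X$ be connected sets of diameter at most $D$, pairwise more than $as$ apart, and let $Q_1,\dots,Q_N$ be walks with ends in $\bigcup S_i$. Then $X$ contains an $s$-fat model of a finite graph $\Delta$ such that:
\begin{enumerate}
\item each $S_i$ lies in a branch set, branch sets have diameter at most $D+r_0$, and every point of the model lies in some $S_i$ or within $r_0$ of some $Q_j$;
\item the branch sets containing the ends of $Q_j$ are joined by a walk in $\Delta$, all of whose branch sets come within $r_0$ of $Q_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:taut} to replace each $Q_j$ by a $10^{6N}s$-taut path. We start with the edgeless model formed by the $S_i$ and absorb these paths one at a time. Each step turns an $F$-fat model into an $r$-fat one, where $F=10^6r$.

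First we tidy the model. For each edge $uv$, take the last point of its path within $F/4$ of the branch set of $u$. Replace the edge by a shortest path from this point to that branch set, and give the remainder of the old path to the branch set of $v$. Now non-incident parts are at least $F/4$ apart, and each edge is a geodesic of length $F/4$ realising the distance between its branch sets.

Let $P$ be the next path. An \emph{excursion} is a subpath of $P$ of length at least $1000r$ whose ends, but no other vertices, are within $r$ of the model. Join each end of each excursion to the model by a geodesic of length $r$, called a \emph{connector}. Among any three connectors, two start at least $1000r$ apart along $P$, and so at least $500r$ apart in $X$. Hence, of three points spaced $100r$ apart in the middle of an old edge, one is more than $20r$ from every connector. Shrink the edge to the segment of length $2r$ around this point, giving the rest to its two branch sets. Add each connector to the branch set it meets. Cut each excursion into an odd number of segments of length between $10r$ and $100r$. These are alternately branch sets and edges, except that the first and last join the branch sets of their connectors.

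We check fatness. Connectors in different branch sets land at least $40r$ apart, and a connector is more than $r$ from the old points of every other part. Interior vertices of excursions are more than $r$ from the old model. Suppose two points on connectors or excursions are within $r$ of each other. The corresponding points of $P$ are then at most $6r$ apart along $P$. If they lie on one excursion, the two parts are equal or incident. Otherwise both lie in end segments whose connectors land within $8r$ of each other, so the two parts are equal.

Between excursions, $P$ stays within $2000r$ of the old model. Consecutive vertices are therefore near equal or incident old parts, and so trace a walk in the old graph. This gives (2) for $P$, and earlier walks survive. The remaining bounds are clear, as there are $N$ steps.
\end{proof}

We find the sets $S_i$ as follows. Given $N$ points and $t\ge1$, there is $\sigma\in[t,100^{N^2}t]$ such that no two of the points have distance in $(\sigma,100\sigma]$. The points then fall into clusters of diameter at most $\sigma$. We take the ball of radius $2\sigma$ about one point of each cluster. These \emph{cluster balls} are more than $96\sigma$ apart.

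The next argument is modelled on the proofs of the coarse Menger theorem for two paths \cite{AHJKW,GP}.

\begin{lemma}\label{lem:thirteen}
Let $r$ be bounded and let $a,b$ be joined by a path in a subgraph $Z\subset X$. There are thirteen walks from $a$ to $b$, within $200kr$ of $Z$, such that whenever $a$ and $b$ are joined in $Z-B(x,100r)$, one of the walks avoids $B(x,r)$.
\end{lemma}

\begin{proof}
The first walk is a $10r$-taut path $P$ given by Lemma~\ref{lem:taut}. Divide its vertices into blocks of $10r$ consecutive ones. A \emph{hop} is a walk from $P(i)$ to $P(j)$, $i<j$, which stays more than $3r$ from $P$ except within $3r$ of its ends. It \emph{covers} the blocks inside $[i+10r,j-10r]$.

Suppose $B(x,r)$ contains $P(t)$ and some path $Q\subset Z$ from $a$ to $b$ avoids $B(x,100r)$. Follow $Q$ from its last vertex within $3r$ of the part of $P$ before $P(t)$, until it is within $3r$ of the part after $P(t)$. Adding two short geodesics gives a hop covering the block of $P(t)$.

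Take a minimal family of these hops covering all such blocks, numbered from left to right. Hops $n$ and $n+2$ cover disjoint sets of blocks, so at least five blocks lie between those covered by hops $n$ and $n+12$. For each residue class modulo $12$, follow $P$ and take the hops in that class. By tautness, if the block of $P(t)$ is covered by a hop in the class then this walk avoids $B(x,r)$.
\end{proof}

\section{Crossing forms}

A \emph{crossing form} on a graph is a bilinear form $\chi$ on its $1$-chains which vanishes on pairs of cycles and satisfies
\begin{equation}\label{eq:sym}
\chi(\alpha,\beta)+\chi(\beta,\alpha)=\langle\partial\alpha,\partial\beta\rangle,
\end{equation}
where the bracket counts common vertices. One should think of $\chi$ as counting crossings in a drawing. Our goal in this section is the following.

\begin{theorem}\label{thm:form}
There are a bounded $K'$ and a crossing form on $X$ which vanishes on all pairs of edges more than $K'$ apart.
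\end{theorem}

\subsection{Small obstructions}
A finite plane graph has a crossing form vanishing on disjoint edges. Indeed, order the edges at each vertex $v$ clockwise from some starting point, and let $\chi(e,f)=[e=f]+\sum_v[e<_vf]$. On cycles, this counts the crossings of one cycle with a slightly displaced copy of the other.

Crossing forms can be pulled back. Suppose $\phi\colon\Gamma\to Y$ sends vertices to vertices and edges to walks. Order the vertices of $\Gamma$ and let $t(u,v)=[u<v,\ \phi u=\phi v]$. If $\chi$ is a crossing form on $Y$, then $\chi(\phi\alpha,\phi\beta)+t(\partial\alpha,\partial\beta)$ is one on $\Gamma$. The second term vanishes on edges with disjoint images. Taking $Y$ to be a point shows that every graph has a crossing form.

We regard chains as linear polynomials in the edges, and extend $\partial$ to a ring homomorphism into the polynomials in the vertices. A \emph{2-cycle} is a sum of products of two cycles. A quadratic is \emph{$s$-far} if the two variables in each of its monomials are more than $s$ apart.

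Symmetric bilinear forms are the same as linear functionals on quadratics. So the differences between crossing forms are exactly the functionals vanishing on 2-cycles. In particular, if the monomials $ef$ of a 2-cycle are pairs of disjoint edges, the sum of $\chi(e,f)$ over them does not depend on $\chi$.

Fix a crossing form $\chi_0$ on $X$. Define a functional by $\nu(ef)=\chi_0(e,f)$ for disjoint edges, and $\nu(ef)=0$ otherwise. To prove Theorem~\ref{thm:form} it suffices to show that $\nu$ vanishes on all $K'$-far 2-cycles. For then some functional agrees with $\nu$ on $K'$-far monomials and vanishes on all 2-cycles, and we add it to $\chi_0$.

\begin{lemma}\label{lem:small}
For every absolute constant $N$ there is a bounded $s_0$ with the following property. Let $z$ be a 2-cycle of a multigraph $\Gamma$ with at most $N$ edges. Let $\phi\colon\Gamma\to X$ send the two edges of each monomial of $z$ to walks more than $s_0$ apart. Then $\nu(\phi z)=0$.
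\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:skeleton} with $s=K$ to the images of the edges and to cluster balls around their ends. The resulting graph $\Delta$ is a $K$-fat minor of $X$, so it is planar. For suitable $s_0$ we obtain a map $\Gamma\to\Delta$ which sends the two edges of each monomial to disjoint walks. Now compare the crossing forms pulled back from $\Delta$ and from $X$.
\end{proof}

\subsection{Linkages}
Let $B$ be a set of vertices of a graph $H$. We say that $B$ \emph{kills} a polynomial in the vertices of $H$ if it becomes zero when we identify variables lying in the same component of $H-B$. The variables in $B$ are left alone.

\begin{lemma}\label{lem:exact}
Let $H$ be a finite graph with a set of terminals. Let $c$ be a sum of products $\partial Q\,\partial Q'$, where $Q,Q'$ are paths between terminals. If every single vertex kills $c$, then $c$ is a sum of such products with $Q$ and $Q'$ disjoint.
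\end{lemma}

\begin{proof}
Let $J$ be the span of the disjoint products. Every vertex kills $J$, and $J$ contains the products from different components, so we may assume $H$ is connected. Fix a terminal $\omega$ and write $c$ as a sum of terms $(x+\omega)(y+\omega)$, with terminals $x,y\ne\omega$.

Say $v$ \emph{dominates} $x$ if it lies on every path from $x$ to $\omega$. The \emph{type} of a term consists of the common dominator $v$ of $x$ and $y$ furthest from $\omega$, together with the unordered pair of classes $C_x,C_y$ of $x,y$. Here a class is $\{v\}$ or a component of $H-v$.

Each type occurs an even number of times. Otherwise choose an odd type with $v$ furthest from $\omega$, and identify variables in $H-v$. Terms not dominated by $v$ vanish, types beyond $v$ cancel, and distinct types at $v$ remain linearly independent. So $v$ does not kill $c$.

It remains to show that pairs $x,y$ and $x',y'$ of one type give the same term modulo $J$. If $C_x\neq C_y$, then a path from $x$ to $x'$ in $C_x$ and a path from $y$ to $\omega$ avoiding $C_x$ show that $(x+x')(y+\omega)\in J$. We then replace $y$ by $y'$ in the same way.

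Suppose $C_x=C_y$ is a component $U$. Having a common dominator in $U$ is an equivalence relation on $U$, and both pairs are inequivalent pairs. Passing through a third such pair, we may assume $y=y'$ and $x\ne x'$. A vertex separating $\{x,y\}$ from $\{x',\omega\}$ would dominate $x$ and $y$, and so lie outside $U$. This is impossible as $U$ is connected. By Menger's theorem, $J$ contains $(x+x')(y+\omega)$ or $(x+\omega)(x'+y)$. Symmetrically it contains $(x+x')(y+\omega)$ or $(x'+\omega)(x+y)$. These three products sum to zero, so $J$ contains the first.
\end{proof}

Fix a root $o\in X$ and a breadth-first spanning tree. Let $h=d(o,\cdot)$, and let the \emph{leg} $\ell_x$ be the tree path from $x$ to $o$. Let $\Pi$ be the ring homomorphism sending each edge $e$ with ends $x,y$ to the cycle $e+\ell_x+\ell_y$, and put $\hat\nu=\nu\circ\Pi$. Note that $\Pi$ fixes every 2-cycle.

A \emph{height function} is a function $g$ such that $g-h$ is $\frac12$-Lipschitz. It drops by at least $\frac12$ at each step down a leg. Let $U_g$ be the subgraph induced on $\{g\ge0\}$, and call $\{0\le g<\frac32\}$ its \emph{rim}. For $x\in U_g$ let $x^g$ be the last vertex of $\ell_x$ in $U_g$. We extend this notation to polynomials. If $y$ is on the rim and $D\ge30$, then
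\begin{equation}\label{eq:leg}
d(v,y)\ge D\ \text{ and }\ g(v)\ge-D/10\quad\Longrightarrow\quad d(v,\ell_y)\ge D/6.
\end{equation}
Indeed, the triangle inequality handles the first $5D/6$ steps of $\ell_y$, and comparing values of $g$ handles the rest.

A \emph{linkage of width $s$} is a product $QQ'$ of two paths, each more than $s$ from the other and from the legs at the ends of the other. A \emph{packet} is a sum of at most $120$ linkages, with at most $15$ different ends in total.

Given a subgraph $Z\subset U_g$, form a graph $H$ by attaching at certain vertices $x\in Z$ a separate copy of the leg from $x$ to $x^g$. We call its free end a \emph{tip}, and say that $H$ is \emph{$Z$ with legs}. It maps to $X$. A ball of $X$ kills a polynomial on $H$ if its preimage does.

\begin{lemma}\label{lem:packet}
For every bounded $s$ there are bounded $\sigma_1\ge s$ and $L$ such that the following holds with $\rho=1000\sigma_1$. Let $H$ be $Z$ with legs, where $g\ge L$ on $Z$. Choose at most $15$ tips which map to the rim, and let $c$ be a sum of products of boundaries of paths between them. If every ball of radius $\rho$ kills $c$, then the image of $c$ in $X$ is the boundary of a packet of width $s$ lying in $\{g\ge-3\sigma_1\}$.
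\end{lemma}

\begin{proof}
Let $r_0$ come from Lemma~\ref{lem:skeleton} with $N=13\binom{15}2$, and let $\sigma_1=100^{226}r_0$. Take cluster balls for the chosen tips, with $\sigma\in[100r_0,\sigma_1]$. For each pair of these tips joined in $H$, apply Lemma~\ref{lem:thirteen} to their attaching vertices in $Z$, with $r=10\sigma_1$, and extend the thirteen walks along the two legs. For suitable $L$ all these walks lie in $U_g$. Lemma~\ref{lem:skeleton} now gives an $s$-fat model of a graph $\Delta$. For each tip, attach a pendant terminal to $\Delta$ at the branch set containing it.

Let $v$ lie in the branch set of a vertex $u\in\Delta$. If two tips are joined in $H$ outside $B(v,\rho)$, then one of their walks avoids $B(v,10\sigma_1)$, so they are joined in $\Delta-u$. Hence $u$ kills $c$, and so do the terminals attached to $u$. By Lemma~\ref{lem:exact}, $c$ is a sum of products of boundaries of disjoint paths in $\Delta$. Quadratics in $15$ variables have dimension $120$, so $120$ products suffice. Each lifts to a pair of paths $Q,Q'$ in the model, more than $s$ apart.

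Let $y$ be an end of $Q'$ and let $v\in Q$. If $v$ lies in a cluster ball then $d(v,y)\ge96\sigma$ and $g(v)\ge-3\sigma$. If not, then $d(v,y)\ge\sigma$ and $g(v)\ge-2r_0$. In both cases \eqref{eq:leg} gives $d(v,\ell_y)>s$.
\end{proof}

The next result is the heart of this section. It fills boundaries by packets in a linear way, one monomial at a time.

\begin{proposition}\label{prop:section}
For every bounded $s$ there are bounded $L_0$, $M=40kL_0$ and $\kappa=200kM$ such that the following holds, with $\sigma_1,\rho$ as above. Let $g$ be a height function and let $Z,Z'$ be components of $U_g$, possibly equal. Call rim vertices $x\in Z$, $y\in Z'$ a \emph{distant pair} if $d(x,y)>\kappa$, and let $a$ belong to such a pair.

Then there are a rim vertex $\omega$ within $\kappa/100$ of $a$ and a number $0\le d\le M/10$ with this property. Let $g'$ be a height function with $g+L_0\le g'\le g+L_0+d$, with equality on the right on $B(\omega,M)$. Then we can assign to each distant pair a packet $\Psi(xy)$ of width $s$ in $\{g'\ge-3\sigma_1\}$ so that, extending $\Psi$ linearly:
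\begin{enumerate}
\item[(a)] if $\zeta$ is a $\kappa$-far sum of monomials $ef$ with $e\subset Z$, $f\subset Z'$, and $\partial\zeta$ involves only rim vertices, then $\partial\Psi(\partial\zeta)=(\partial\zeta)^{g'}$;
\item[(b)] every monomial of $\partial\Psi(xy)$ is $\kappa/4$-far, or is $\rho$-far and involves $\omega^{g'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $L_0=L+100\rho$. Members of distant pairs have $h\ge\kappa/4-1$, so their legs, and those of nearby vertices, are long enough for what follows. Legs from the rim of $U_g$ to the rim of $U_{g'}$ have length at most $M$. Write $\bar x$ for the tip of the leg at $x$.

\smallskip\noindent\emph{Case 1: $d(Z,Z')>20\rho$.} Take $\omega=a$ and $d=0$, and let $H$ be $Z\cup Z'$ with legs. Form a bipartite graph on the members of distant pairs, joining $x\in Z$ to $y\in Z'$ when $d(x,y)>\kappa/3$. Given three distant pairs $x_iy_i$, one of $x_1y_2$, $x_3y_2$, $x_3y_1$ is an edge. So every component of this graph has diameter at most $7$.

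Fix a breadth-first spanning forest. Let $\gamma(xy)$ be the sum of $\bar u\bar v$ over the edges $uv$ of the fundamental cycle of $xy$, or zero for a forest edge. It involves at most $15$ tips. For fixed $z\in Z$ and $z'\in Z'$ it equals $\sum(\bar u+z)(\bar v+z')$. By \eqref{eq:leg}, no $\rho$-ball meets both $Z$ with the leg at $u$ and $Z'$ with the leg at $v$. So every $\rho$-ball kills $\gamma(xy)$, and Lemma~\ref{lem:packet} gives $\Psi(xy)$. In (a), the monomials of $\partial\zeta$ form a subgraph with even degrees, which is the sum of the fundamental cycles of its edges. Both conclusions follow.

\smallskip\noindent\emph{Case 2: $d(Z,Z')\le20\rho$.} Let $Z^+$ be the union of $Z$, $Z'$ and a shortest path between them. In this case, rim vertices will mean those of $Z\cup Z'$.

We first choose $\omega$. For a rim vertex $x$, let $x_j$ be the last vertex of $\ell_x$ in the subgraph $V_j$ induced on $\{g\ge-jL_0\}$. Call $x$ \emph{$j$-good} if every rim vertex $y$ whose leg comes within $2\rho$ of $\ell_x[x,x_{j+1}]$ is joined to $x$ in $V_j$ by a path of length at most $M$. We claim that some $\omega$ within $(k+1)M$ of $a$ is $j$-good for some $1\le j\le2k+1$.

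Suppose $y$ witnesses that $x$ is not $j$-good. Then $d(x,y)\le M$, and $x_j,y_j$ are more than $20kL_0$ apart in $V_j$. The short geodesic between the two legs must leave $V_j$, and so both $x_j$ and $y_j$ are within $10L_0$ of $x_{j+2}$ in $V_{j+2}$. If the claim fails, induction on $i$ therefore shows that the ball of radius $10iL_0$ about $x_{2i+1}$ in $V_{2i+1}$ has at least $2^i$ vertices, for every rim vertex $x$ within $(k+1-i)M$ of $a$. For $i=k+1$ this contradicts the growth hypothesis.

Fix such $\omega$ and $j$, and put $d=jL_0$. Let $H$ be the subgraph induced on $\{g\ge-50\rho\}\cup(V_j\cap B(\omega,M))$, with legs down to the rim of $U_{g'}$ at all rim vertices. For vertices $u,v$ of $H$, the \emph{signature} of $(u+\bar\omega)(v+\bar\omega)$ is its class modulo the polynomials killed by all $\rho$-balls. In each signature attained by the tips of a distant pair $x,y$, choose one such pair $x',y'$, and set
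\[
\gamma(xy)=(\bar x+\bar\omega)(\bar y+\bar\omega)+(\bar x'+\bar\omega)(\bar y'+\bar\omega).
\]
Lemma~\ref{lem:packet} gives $\Psi(xy)$. A polynomial killed by a ball has no monomial with both variables in that ball, which proves (b).

For an edge $e$ of $Z\cup Z'$, let $\hat e\subset H$ be $e$ extended by the legs at its rim ends. Replacing rim vertices by tips turns $\partial\zeta$ into
\[
\sum_{xy\in\partial\zeta}(\bar x+\bar\omega)(\bar y+\bar\omega)=\sum_{ef\in\zeta}\partial\hat e\,\partial\hat f.
\]
The nonzero products $(u+\bar\omega)(v+\bar\omega)$ are linearly independent. So (a) follows if the four such products in each $\partial\hat e\,\partial\hat f$ pair off by signature.

We claim that, after possibly exchanging $e$ and $f$, there is a path in $H$ from $\bar\omega$ to $\hat f$ which stays more than $2\rho$ from $\hat e$. Suppose the leg from $\omega$ to $\bar\omega$ comes within $2\rho$ of one of the two, say $\hat f$. If it comes this close to a leg of $\hat f$ we use goodness, and otherwise we use a geodesic to $f$. Either path stays within $M$ of $\omega$, and so far from $\hat e$. If the leg comes within $2\rho$ of neither, follow it and then a path in $Z^+$ towards $e$. Stop at the first vertex within $2\rho+1$ of one of the two, say $\hat f$, and continue along a geodesic and, if necessary, up a leg to $f$. This last portion lies in $\{g\ge-50\rho\}$. The claim follows.

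Let $\partial\hat e=u+u'$ and let $v$ be either end of $\hat f$. Every $\rho$-ball misses $\hat e$ or misses a path from $v$ to $\bar\omega$, and so kills $(u+u')(v+\bar\omega)$. This is the required pairing.
\end{proof}

We call $\Psi$ a \emph{filling} for $Z,Z'$, \emph{rooted} at $\omega$. If there is no distant pair we put $\Psi=0$.

\subsection{Large obstructions}
Let $s_0$ come from Lemma~\ref{lem:small}, for an absolute constant $N$ determined in the next proof. Put $s_1=\kappa(s_0)$ and $K'=\kappa(s_1)$.

\begin{lemma}\label{lem:relation}
Let $\zeta_1,\dots,\zeta_n$ be packets of width $s_1$ in $U_g$. Suppose that for every monomial $xy$ of each $\partial\zeta_i$, the parts of $\ell_x$ and $\ell_y$ in $U_g$ are more than $s_1$ apart. If $\sum(\partial\zeta_i)^g=0$ then $\sum\hat\nu(\zeta_i)=0$.
\end{lemma}

\begin{proof}
Extending the paths of $\zeta_i$ along their legs to the rim gives an $s_1$-far quadratic with boundary $c_i=(\partial\zeta_i)^g$. It splits according to pairs of components of $U_g$. For each pair choose a filling of width $s_0$, with $g'=g+L_0+d$, and combine these into one linear map $\Psi$. Since $\sum\Psi(c_i)=0$, it suffices to prove that $\hat\nu(\zeta_i+\Psi(c_i))=0$ for each $i$.

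This is a sum of at most $121$ packets. Its image under $\Pi$ consists of products of two far paths, products of a path and a far leg, and products of two legs. By (a), the last of these add up to
\[
\sum_{xy\in\partial\zeta_i}(\ell_x\ell_y+\ell_{x^g}\ell_{y^g})+\sum_{xy\in c_i}(\ell_x\ell_y+\ell_{x^{g'}}\ell_{y^{g'}}),
\]
where $g'$ depends on the components containing $x,y$. Each bracket has the form
\[
\ell_x\ell_y+\ell_{x'}\ell_{y'}=\ell_x[x,x']\,\ell_y+\ell_{x'}\,\ell_y[y,y'].
\]
By our hypothesis and \eqref{eq:leg}, these are products of paths more than $s_1/10>s_0$ apart.

The legs involved form a tree. Suppress its vertices of degree two, other than the root and those named above, and add an edge for each path of each linkage. The resulting multigraph has at most $N$ edges, for an absolute constant $N$. Our element lifts to a 2-cycle of this multigraph with the same expansion, so Lemma~\ref{lem:small} applies.
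\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:form}]
Let $z$ be a $K'$-far 2-cycle and put $g_r=h-r$. A \emph{block at level $r$} is the sum of the monomials $ef$ of $z$ with $e\subset Z$ and $f\subset Z'$, for two components $Z,Z'$ of $U_{g_r}$. As $z$ is a 2-cycle, the boundary of a block involves only vertices with $h=r$. We use fillings of width $s_1$, with
\[
g'=g_r+L_0+\max\bigl\{0,\ d-\tfrac12d(\cdot,B(\omega,M))\bigr\}.
\]
We prove by downward induction on $r$ that
\begin{equation}\label{eq:ind}
\hat\nu(\zeta)=\hat\nu(\Psi(\partial\zeta))
\end{equation}
for every block $\zeta$ and every such filling $\Psi$ for its pair of components. For large $r$ all blocks vanish. For $r=0$ we have $\zeta=z$ and $\partial z=0$, so \eqref{eq:ind} gives $\nu(z)=0$, as required.

Order the edges by the height of their lower ends. For any edge $e$, the sum of the edges $f$ with $ef\in z$ is a cycle. If the lower end of $e$ has height $r$, the edges of this cycle which come after $e$ therefore form cycles, and paths with ends at height $r$ or $r+1$. Hence $\zeta$ is a sum of blocks at level $r+1$ and of $K'$-far products $eQ$, where $e$ is such an edge and $Q$ is such a cycle or path. Heights $r$ and $r+1$ make up the rim of $U_{g_r}$, so (a) applies to every summand. We check \eqref{eq:ind} for each.

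If $Q$ is a cycle then $\partial(eQ)=0$, and $\Pi(eQ)$ is a product of disjoint cycles, so both sides vanish. If $Q$ is a path then $eQ$ is a linkage of width $s_1$ by \eqref{eq:leg}. We apply Lemma~\ref{lem:relation} to it and the packets of $\Psi(\partial(eQ))$, with height function $g'+3\sigma_1$. The hypothesis on legs follows from (b).

Finally let $\zeta'$ be a block at level $r+1$. By induction we may assume $\partial\zeta'\neq0$. One variable of any monomial of $\partial\zeta'$ is more than $K'/2$ from $\omega$. So $\zeta'$ has a filling $\Psi'$ whose root $\omega'$ is more than $K'/3$ from $\omega$. Let $g''$ be its height function, and put $g^*=\max\{g',g''\}+3\sigma_1$.

Consider the packets of $\Psi(\partial\zeta')$ and $\Psi'(\partial\zeta')$. The legs at their ends have length at most $M$ in $U_{g^*}$. Moreover $g^*=g'+3\sigma_1$ outside $B(\omega',3M)$, and $g^*\le g''+3\sigma_1+1$ outside $B(\omega,3M)$. So the legs of a packet which start within $10M$ of its own root have length at most $6\sigma_1+5$ in $U_{g^*}$. By (b), Lemma~\ref{lem:relation} applies. It gives $\hat\nu(\Psi(\partial\zeta'))=\hat\nu(\Psi'(\partial\zeta'))$, which equals $\hat\nu(\zeta')$ by induction.
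\end{proof}

\section{Drawings}

\subsection{Sharp forms}
Call a bilinear form on chains \emph{sharp} if it vanishes on every pair of edges which do not touch. We first pass to a graph with a sharp crossing form. The partition used below is that of Miller, Peng and Xu \cite{MPX}; see also \cite{F}.

\begin{lemma}\label{lem:sharp}
The graph $X$ is quasi-isometric, with bounded constants, to a graph $G$ which has a sharp crossing form and whose balls of radius $180k$ have at most $2^k$ vertices.
\end{lemma}

\begin{proof}
Put $c=2k+5$, $\eta=3cK'$ and $r=2\eta(3k+5)$. Give the vertices independent exponential variables $\delta_v$ with median $2\eta$. Call $x$ \emph{bad} if some $v\in B(x,2r)$ has $\delta_v>r$, or if more than $c$ of the numbers $\delta_v-d(x,v)$, for $v\in B(x,2r)$, are less than $2\eta$ from their maximum. The first event has probability at most $2^{-c}$. So does the second, by conditioning on the $(c+1)$-st largest number and using memorylessness. Whether $x$ is bad is independent of the corresponding events outside $B(x,4r)$. By the Lov\'asz local lemma and compactness, there is an outcome with no bad vertex.

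Assign each $x$ to the vertex $v$ maximising $\delta_v-d(x,v)$, breaking ties by a fixed order. This partitions $X$ into connected cells of radius at most $r$, and every ball of radius $2cK'$ meets at most $c$ cells.

Now enlarge the cells. Whenever two enlarged cells are within $K'$ of each other and have not yet been declared adjacent, declare them adjacent and add a shortest path between them to one of the two. Each enlarged cell stays within $cK'$ of the original. Indeed, the first point $x$ to violate this ends a chain of $c$ paths added to one cell. These lead to $c$ other enlarged cells, so $B(x,2cK')$ would meet $c+1$ original cells.

Let $G$ be the graph of declared adjacencies. Map each cell to one of its original vertices, and each edge to a walk in the union of its two enlarged cells. This is a quasi-isometry with bounded constants, and is injective on vertices. Edges which do not touch have images more than $K'$ apart. So the form of Theorem~\ref{thm:form} pulls back to a sharp form.
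\end{proof}

The rest of this section proves the following.

\begin{theorem}\label{thm:draw}
Let $G$ be a finite connected graph with a sharp crossing form, whose balls of radius $180k$ have at most $2^k$ vertices. Then there are connected subgraphs $\Gamma_v$ of a finite plane graph, for $v\in V(G)$, such that $\Gamma_u$ meets $\Gamma_v$ if $u,v$ are adjacent, and only if $d(u,v)=O(k^2)$.
\end{theorem}

Put $R=500k$, $m=2R$, $A=3m+2$, $B_0=4RA$ and $H=10B_0$. A walk $x_0\dots x_n$ is \emph{tame} if $d(x_i,x_j)\le6$ implies $|i-j|\le m$. For closed walks we measure $|i-j|$ cyclically.

\begin{lemma}\label{lem:ear}
Let $S$ be a set of vertices of a graph $Y$ such that $Y-S$ is isomorphic to a subgraph of $G$, and call $d(\cdot,S)$ the depth. Suppose a path of depth at least $R$ has ends of depth $R$, with nearest points $p,q\in S$ satisfying $d(p,q)>3R$. Then there is a tame walk $x_0\dots x_n$ from $p$ to $q$ in which $x_i$ has depth at least $\min\{i,n-i,10\}$.
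\end{lemma}

\begin{proof}
By Lemma~\ref{lem:taut}, applied in $Y-S$, the two ends are joined by a $30$-taut path of depth at least $100$. Take geodesics from the ends to $p$ and $q$. They are more than $R$ apart. Take a minimal subpath of the taut path with one end within $6$ of each geodesic. Join it to them by shortest paths, and follow them to $p$ and $q$. A vertex of the subpath within $6$ of an added portion is within $12$ of the corresponding end of the subpath. Tameness now follows from tautness.
\end{proof}

\subsection{Patches}
In this subsection we fix a tame closed walk $C_0$ in $G$ of length more than $100m$, and a set $V_0\subset V(G)$. Write $N(U)$ for the set of vertices outside $U$ with a neighbour in $U$. We assume:
\begin{itemize}
\item[$(\dagger)$] if $U\subset G-C_0$ is connected and $N(U)$ has diameter at most $B_0$, then $U\cap V_0$ lies within $20H$ of $N(U)$.
\end{itemize}

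On a linearly ordered set, let $\lambda$ be the bilinear form with $\lambda(a,b)=[a<b]$. Then
\begin{equation}\label{eq:lambda}
\lambda(S,S')+\lambda(S',S)=|S||S'|+\langle S,S'\rangle.
\end{equation}
On sets of even size, $\lambda$ depends only on the cyclic order. For four distinct points, $\lambda(a+b,c+d)=1$ exactly when the two pairs interlace.

A \emph{patch} is a finite graph $Y$ with a cyclically ordered set $T$ of \emph{terminals}, a \emph{label} in $V(G)$ for each vertex, and a bilinear form $\chi$. The other vertices are \emph{inner}, and edges between terminals are \emph{chords}. We require the following.
\begin{enumerate}
\item[(P1)] The labels embed $Y-T$ in $G-C_0$. An inner vertex with no terminal neighbour has all the edges which its label has in $G$.
\item[(P2)] The labels at the ends of a chord are at most $A$ apart. For other edges they are at most $1$ apart.
\item[(P3)] The form $\chi$ is sharp and satisfies \eqref{eq:sym}, and $\chi(\alpha,\beta)=\lambda(\partial\alpha,\partial\beta)$ whenever both boundaries lie in $T$.
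\end{enumerate}
By (P1), every component of $Y$ contains a terminal. By (P3), two walks with interlacing terminal ends must touch.

Place the terminals in order on the boundary of a disc. A \emph{drawing} of the patch assigns to each vertex $v$ a nonempty finite union $\Gamma_v$ of points and segments in the disc, such that:
\begin{enumerate}
\item[(D1)] the sets of adjacent vertices meet;
\item[(D2)] the set of a terminal is connected and contains its boundary point, and the set of an inner vertex $v$ lies in one component of the union of the sets whose labels are within $1$ of that of $v$;
\item[(D3)] if two sets with labels in $V_0$ meet, then the labels are at most $100H$ apart.
\end{enumerate}

We will draw every patch by induction on the number of inner vertices. The constants in these definitions do not change during the induction. Call a patch \emph{tight} if, for every chord $uv$, the terminals with labels more than $5A$ from that of $u$ all lie on one side of the chord.

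\begin{lemma}\label{lem:split}
A patch $Y$ has a drawing, provided that every tight patch with at most as many inner vertices has one.
\end{lemma}

\begin{proof}
Draw the chords straight. Chords whose segments meet must touch in $Y$. Say a chord is \emph{$j$-near} a terminal $c$ if one of its ends is joined to $c$ by a path of at most $j$ chords.

We cut the disc along the chords one at a time, keeping a set of edges for each cell. Initially this consists of all edges other than chords. Suppose the next chord $e$ meets the interior of a cell, and let $S$ be the set of vertices touching $e$. The terminals in a component of $Y-S$ all lie on one side of $e$. Assign the component to that side, or to either side if it has no terminal. Each edge of the cell with an end outside $S$ goes to the side of that end, and the other edges go to both sides. Also, for each inner vertex $x\in S$ on an edge of the cell, add one edge of $Y$ from $x$ to an end of $e$ to both sides.

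Let $c$ be a terminal on an edge of a cell $\Phi$. Every chord which was used to cut out $\Phi$ and separates $c$ from $\Phi$ is $2$-near $c$. Indeed, a terminal is sent to the far side of $e$ only if it touches $e$. And an earlier cut which separates an end of $e$ from the cell must cross $e$.

Now let $\Phi$ be a final cell. We claim that every chord $e$ separating $c$ from $\Phi$ is $4$-near $c$. Otherwise $e$ misses the connected union of the $2$-near chords, which therefore lie on the same side of $e$ as $c$. Move straight from an interior point of $\Phi$ towards $c$, until just past $e$. We cross no $2$-near chord, and hence no chord used to cut out $\Phi$. So $e$ meets the interior of $\Phi$, a contradiction.

Let $Y_\Phi$ be the subgraph induced on the ends of the edges of $\Phi$, with the restricted order and form. During the process, each inner vertex keeps either all its edges or an edge to a terminal. So $Y_\Phi$ is a patch, and it is tight by the claim. Draw it in a small disc about a generic point of $\Phi$.

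Give each vertex of $Y$ the union of its sets in these drawings. To the set of a terminal $c$, add its boundary point and all $4$-near chords. For each $Y_\Phi$ containing $c$, add also the portion inside $\Phi$ of the radial segment from $c$ to the small disc. These segments arrive in the correct cyclic order, and each starts at $c$ or on a $4$-near chord. All new intersections are between labels at most $11A$ apart. Whenever an inner vertex was sent to both sides of a chord, both sides received an edge from it to the same terminal. This gives (D2).
\end{proof}

\begin{lemma}\label{lem:cut}
Let $Y$ be a tight patch, and let $P=x_0\dots x_n$ be a walk as in Lemma~\ref{lem:ear} with $S=T$. Suppose the labels of its ends $p,q$ are more than $3RA$ apart. If all patches with fewer inner vertices have drawings, then so does $Y$.
\end{lemma}

\begin{proof}
We construct a patch $Y_1$ on one side of $P$. A chord at $p$ does not touch a chord at $q$, so the two cannot interlace. We may therefore cut the cyclic order in the arc from $q$ to $p$, after the neighbours of $q$ and before those of $p$. Split $\partial=\partial_T+\partial_I$ into its terminal and inner parts, and put
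\[
\psi(\alpha,\beta)=\chi(\alpha,\beta)+\lambda(\partial_T\alpha,\partial_T\beta).
\]
By (P3), $\psi(\alpha,P)=w(\partial_I\alpha)$ for a function $w$ on the inner vertices.

Let $S_P$ be the set of vertices touching $x_1\dots x_{n-1}$. For an inner neighbour $x\notin S_P$ of $p$, we may add
\[
[x_0x_1\in\alpha][x\in\partial\beta]+[x_0x_1\in\beta][x\in\partial\alpha]
\]
to $\chi$. This preserves (P3) and changes $w$ only at $x$. So we may assume $w=1$ on all such neighbours of $p$, and likewise of $q$.

The inner vertices of $Y_1$ are those of $Y-S_P$ with $w=1$. Its \emph{old} terminals are the terminals from $p$ to $q$, together with the terminal neighbours of $p$ and $q$. These vertices keep their edges from $Y$. For each vertex of $S_P$ we add a copy $b$ as a \emph{new} terminal, and choose a \emph{foot} $x_{i(b)}$ touching the original, with $0<i(b)<n$. Join new terminals $b,b'$ if $|i(b)-i(b')|\le m$. Join an inner vertex or old terminal $y$ to $b$ if $y$ touches the original or the foot of $b$. Order the new terminals first, by decreasing $i(b)$, and then the old terminals. Let $\lambda_1$ be the form of this order, and let $\partial_1$ be the terminal part of the boundary. Conditions (P1) and (P2) are immediate.

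To an edge $e$ of $Y_1$ we associate chains $\hat e,\check e$ in $Y$. If $e$ has no new end, both equal $e$. If it has two, both vanish. If $e=yb$ has one, they run from $y$ to the foot, through the original of $b$ if necessary, and then along $P$ to $p$ and to $q$ respectively. Define
\[
\chi_1(e,f)=\psi(\hat e,\hat f)+\lambda_1(\partial_1e,\partial_1f).
\]
The map $e\mapsto\hat e$ preserves inner boundaries. So both identities in (P3) follow from those for $Y$, using \eqref{eq:lambda}.

To prove sharpness, suppose $e,f$ do not touch in $Y_1$. By \eqref{eq:sym} we may exchange them freely. If $e$ has two new ends then no end of $f$ lies between them, and $\chi_1(e,f)=0$. So assume each has at most one new end.

After possibly exchanging them, $\hat e$ does not touch $\check f$. This is clear if neither has a new end, and follows from tameness if both do. Suppose just one does. The other can touch $P$ only in $\{x_0,x_1\}$ or only in $\{x_{n-1},x_n\}$. It touches neither the foot nor the original of the new end, so we may run from the foot towards the opposite end of $P$.

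Write $I_e,O_e,N_e$ for the inner, old and new ends of $e$. If $N_f\ne\emptyset$ then $\check f$ contains $q$, so $O_e$ comes before $q$. If $N_e\neq\emptyset$ then $O_f$ comes after $p$. If both are nonempty then $N_f$ comes before $N_e$. Since $\hat f=\check f+|N_f|P$, we get
\begin{align*}
\psi(\hat e,\hat f)&=\lambda\bigl(O_e+|N_e|p,\ O_f+|N_f|q\bigr)+|N_f||I_e|\\
&=\lambda(O_e,O_f)+|N_e||O_f|+|N_f|\bigl(|O_e|+|N_e|+|I_e|\bigr)
=\lambda_1(\partial_1e,\partial_1f).
\end{align*}
Thus $Y_1$ is a patch. Reversing $P$ gives a patch $Y_2$, in which we order the new terminals oppositely. Before the adjustments, its function $w$ is complementary to the first. So an edge of $Y$ which does not touch $P$ lies in $Y_1$ or $Y_2$. An edge which touches $P$ has an end with copies in both. Hence every edge of $Y$ has a copy in one of the two.

Draw $Y_1$ and $Y_2$ in two small discs, and join the two copies of each new terminal by disjoint arcs. It remains to join the boundary point of each terminal to its old copies. These occur around the two discs in the order of $T$, except within the two arcs spanned by the chords at $p$ and at $q$. By tightness, all labels in these arcs are within $5A$ of that of $p$ or $q$, respectively. So we let all the curves from each arc pass through a common point, and keep the others disjoint.

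Give each vertex the union of its curves and of the sets of its copies. A terminal's old and new copies are adjacent, so its set is connected. A vertex which is inner in both patches is adjacent in both to $p$, or in both to $q$. This gives (D2).
\end{proof}

\begin{proposition}\label{prop:patch}
Every patch has a drawing.
\end{proposition}

\begin{proof}
By induction and Lemma~\ref{lem:split}, we may assume $Y$ is tight. Let the depth be $d(\cdot,T)$, and let $t(x)$ be a nearest terminal to $x$. Let $W$ range over the components of the subgraph of depth more than $R$. By Lemmas~\ref{lem:ear} and~\ref{lem:cut}, we may assume that $t(x)$ and $t(y)$ have labels at most $3RA$ apart for all $x,y\in N(W)$. By (P1) and $(\dagger)$, the labels of $W$ which lie in $V_0$ are then within $20H$ of the labels of $N(W)$.

Give a vertex $x$ of depth at most $R$ the point $t(x)$ and the segments $[t(x),t(y)]$, for its neighbours $y$ of depth at most $R$. Give every vertex of $W$ all the segments $[t(x),t(y)]$ with $x,y\in N(W)$. Conditions (D1) and (D2) hold.

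Each segment corresponds to a walk between its ends, made of two geodesics and either an edge or a path through $W$. If two segments meet then their walks touch. Either both pass through the same $W$, or they touch at depth at most $R+1$. In both cases (D3) follows.
\end{proof}

\begin{proposition}\label{prop:cycle}
There are connected subgraphs $\Gamma_v$ of a finite plane graph, for $v\in V(G)$, such that the sets of adjacent vertices meet. If $\Gamma_u$ meets $\Gamma_v$, and $V_0$ contains $u$, $v$ and their neighbours, then $d(u,v)\le100H+2$.
\end{proposition}

\begin{proof}
We cut $G$ along $C_0=x_0\dots x_n$ into two patches. There is a function $w$ on $V(G)$ with $\chi(\alpha,C_0)=w(\partial\alpha)$. The terminals of both patches are the vertices touching $C_0$, ordered by a choice of feet. Join two of them if their feet are cyclically at most $3m$ apart. Divide the other vertices between the patches according to $w$. An edge which does not touch $C_0$ has the same value of $w$ at both ends, so every edge of $G$ lies in a patch.

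Fix one of the two. Define $\hat e$ as before, running back along $C_0$ to $x_0$, and let $N_e$ be the set of terminal ends of $e$. Put
\[
\chi_1(e,f)=\chi(\hat e,\hat f)+\lambda(N_e,N_f)+\tau(e)|N_f|+\tau(f)|N_e|.
\]
Both identities in (P3) hold for any function $\tau$, and for either direction of the order. We choose these to make $\chi_1$ sharp.

Consider edges with exactly one terminal end. If $e,f$ have feet $x_i,x_j$ with $m<i$ and $i+3m<j<n-m$, then tameness gives
\[
\chi(\hat e,\hat f)=\chi(\hat e,C_0)+\chi(x_0\dots x_m,\ x_{n-m}\dots x_n).
\]
This is independent of $e$ and $f$. Choose the direction of the order so that $\lambda(N_e,N_f)$ takes the same value.

Next let the foot of $e$ be within $m$ steps of $x_0$, and let the feet of $f,f'$ be more than $2m$ steps from $x_0$. Then $\hat f+\hat f'$ is a walk between vertices with equal $w$, and one of $\hat e$ and $\hat e+C_0$ does not touch it. So $\chi(\hat e,\hat f)+\lambda(N_e,N_f)$ does not depend on $f$, and we let $\tau(e)$ be this value. Put $\tau=1$ on the chords whose short arc passes the start of the order, and $\tau=0$ on all remaining edges. Then for a chord $e$ disjoint from $f$, the value $\chi_1(e,f)$ counts the ends of $f$ in the short arc of $e$. An edge with no terminal end touches $\hat f$ only if it touches $f$. So $\chi_1$ is sharp.

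Draw the two patches in disjoint discs on the sphere, reflecting one if necessary, and join the two copies of each terminal across the annulus between them. Finally, replace the set of each vertex $v$ by the component containing it of the union of the sets of $v$ and its neighbours.
\end{proof}

\subsection{Narrow cuts}
It remains to remove the assumption $(\dagger)$.

\begin{proof}[Proof of Theorem~\ref{thm:draw}]
Fix $o\in G$ and let $h=d(o,\cdot)$. Consider the components $W$ of $\{h\ge t\}$, for multiples $t\ge0$ of $H$. They form a tree under inclusion. The \emph{base} of $W$ is its set of vertices of height $t$. Call $W$ \emph{narrow} if its base has diameter at most $10H$, and \emph{marked} if it or its parent is narrow. A marked component has base of diameter at most $12H$. Its \emph{core} is what remains after deleting the marked components strictly inside it. The cores partition $V(G)$.

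Let $W$ be marked and let $V_0$ be the $13H$-neighbourhood of its core. We claim that the conclusion of Proposition~\ref{prop:cycle} holds. If $W$ is narrow then $V_0$ has diameter at most $40H$, and we let every $\Gamma_v$ be the same point.

Otherwise take $p,q$ in the base with $d(p,q)>10H$. Let $\gamma$ be a geodesic from $o$ to $p$, and let $c$ be its vertex of height $t-2H$. A geodesic from $o$ to $q$, followed by a path in $W$ to $p$, avoids $B(c,H)$. So it has a subpath at distance at least $R$ from $\gamma$, whose ends are at distance $R$ from points $c^-,c^+\in\gamma$. These lie at least $H-R$ below and above $c$. Lemma~\ref{lem:ear} with $S=\gamma$ gives a walk which, together with $\gamma[c^-,c^+]$, forms a tame closed walk $C_0$.

We verify $(\dagger)$. Let $U$ be as there and fix $x\in N(U)$. It suffices to show that any vertex $y\in U$ of the core is within $2H$ of $x$. Note that if $o\notin U$, then geodesics from $U$ to $o$ pass through $N(U)$, and so
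\begin{equation}\label{eq:neck}
d(u,x)\le h(u)-h(x)+2B_0\quad\text{for all }u\in U.
\end{equation}

Suppose $h(x)+B_0<t$. Then $W\subset U$, so $\gamma[c^+,p]$ meets $N(U)$ and $h(x)\ge t-2H$. The segment $\gamma[o,c^-]$ is too far away to meet $N(U)$, so $o\notin U$. But then \eqref{eq:neck} shows that $W$ is narrow.

Thus $h(x)+B_0\ge t$. Then $\gamma[o,c]$ misses $N(U)$, and again $o\notin U$. Let $t'>t$ be the first multiple of $H$ exceeding $h(x)+B_0$. By \eqref{eq:neck}, every component of $\{h\ge t'\}$ meeting $U$ is narrow. Hence $h(y)<t'$ and $d(y,x)\le2H$. This proves the claim.

We now glue. In the drawing for $W$, consider the base of $W$ and the base of each maximal marked component inside it. In each such base choose a vertex $a$, and enlarge the set of every vertex $v$ of the base by the sets along a geodesic from $v$ to $a$. The sets of each base now share a point. Keep only the sets of the core and of these bases. Each base other than $\{o\}$ appears in two drawings, and we identify its two shared points. Gluing planar graphs at single vertices in a tree pattern preserves planarity. Each vertex of $G$ receives the union of its sets, of which there are at most two. Sets which meet belong to vertices at distance $O(H)=O(k^2)$.
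\end{proof}

We can now assemble the main result.

\begin{mainagain}
Let $X$ be a connected graph in which every ball of radius $k^CK$ has at most $2^k$ vertices. Suppose $X$ contains neither $K_5$ nor $K_{3,3}$ as a $K$-fat minor. Then $X$ is $k^CK$-quasi-isometric to a planar graph.
\end{mainagain}

\begin{proof}
Let $G$ be the graph of Lemma~\ref{lem:sharp}. If $G$ is finite, Theorem~\ref{thm:draw} shows that it is $O(k^2)$-quasi-isometric to a string graph, and we are done by Theorem~\ref{thm:string}.

Otherwise exhaust $G$ by finite connected induced subgraphs $G_n$. These inherit the hypotheses of Theorem~\ref{thm:draw}, so each is quasi-isometric to a planar graph $P_n$, with uniformly bounded constants. Contracting the Voronoi cells of the image of $G_n$ in $P_n$, we may assume that $V(P_n)\subset V(G_n)$ and that the inclusion is such a quasi-isometry. As $G$ is locally finite, a subsequence of the $P_n$ converges on every ball of $G$. The limit is quasi-isometric to $G$ with bounded constants. It is countable and its finite subgraphs are planar, so it is planar \cite{DS}.
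\end{proof}

\begin{remark}\label{rmk:growth}
The growth hypothesis enters in three places: Lemma~\ref{lem:taut}, the choice of $\omega$ in Proposition~\ref{prop:section}, and Lemma~\ref{lem:sharp}. Each time it stops a sequence of short corrections from drifting far from where it began. Such a drift needs exponential branching, as in the binary trees which underlie the counterexamples of \cite{NSS,DHIM,ADG2}. Planar graphs can contain these trees too, so a proof of the full conjecture would have to accommodate them.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{ADG1} S.~Albrechtsen, M.~Distel, and A.~Georgakopoulos. Excluding $K_{2,t}$ as a fat minor. arXiv:2510.14644.

\bibitem{ADG2} S.~Albrechtsen, M.~Distel, and A.~Georgakopoulos. Small counterexamples to the fat minor conjecture. arXiv:2601.05761.

\bibitem{AHJKW} S.~Albrechtsen, T.~Huynh, R.~W. Jacobs, P.~Knappe, and P.~Wollan. A Menger-type theorem for two induced paths. \emph{SIAM J. Discrete Math.} 38 (2024).

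\bibitem{AJKW} S.~Albrechtsen, R.~W. Jacobs, P.~Knappe, and P.~Wollan. A characterisation of graphs quasi-isometric to $K_4$-minor-free graphs. Preprint, 2024.

\bibitem{AP} L.~Auslander and S.~V. Parter. On imbedding graphs in the sphere. \emph{J. Math. Mech.} 10 (1961).

\bibitem{CCTZ} H.-C. Chang, J.~Conroy, Z.~Tan, and D.~W. Zheng. $O(1)$-distortion planar emulators for string graphs. Preprint, 2025.

\bibitem{CDNRV} V.~Chepoi, F.~Dragan, I.~Newman, Y.~Rabinovich, and Y.~Vax\`es. Constant approximation algorithms for embedding graph metrics into trees and outerplanar graphs. \emph{Discrete Comput. Geom.} 47 (2012).

\bibitem{D} J.~Davies. String graphs are quasi-isometric to planar graphs. arXiv:2510.19602.

\bibitem{DHIM} J.~Davies, R.~Hickingbotham, F.~Illingworth, and R.~McCarty. Fat minors cannot be thinned (by quasi-isometries). arXiv:2405.09383.

\bibitem{DS} G.~A. Dirac and S.~Schuster. A theorem of Kuratowski. \emph{Indag. Math.} 16 (1954).

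\bibitem{F} A.~Filtser. Scattering and sparse partitions, and their applications. \emph{Proc. ICALP}, 2020.

\bibitem{FP} K.~Fujiwara and P.~Papasoglu. A coarse-geometry characterization of cacti. Preprint, 2023.

\bibitem{GP} A.~Georgakopoulos and P.~Papasoglu. Graph minors and metric spaces. \emph{Combinatorica} 45 (2025).

\bibitem{vdH} H.~van der Holst. Algebraic characterizations of outerplanar and planar graphs. \emph{European J. Combin.} 28 (2007).

\bibitem{vK} E.~R. van Kampen. Komplexe in euklidischen R\"aumen. \emph{Abh. Math. Sem. Univ. Hamburg} 9 (1933).

\bibitem{M1} J.~P. MacManus. A note on quasi-transitive graphs quasi-isometric to planar (Cayley) graphs. arXiv:2407.13375.

\bibitem{M2} J.~P. MacManus. Fat minors in finitely presented groups. arXiv:2408.10748.

\bibitem{M3} J.~P. MacManus. Minor exclusion and planar rigidity. arXiv:2610.12576.

\bibitem{MPX} G.~L. Miller, R.~Peng, and S.~C. Xu. Parallel graph decompositions using random shifts. \emph{Proc. SPAA}, 2013.

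\bibitem{NSS} T.~Nguyen, A.~Scott, and P.~Seymour. A counterexample to the coarse Menger conjecture. arXiv:2401.06685.

\bibitem{PSS} M.~J. Pelsmajer, M.~Schaefer, and D.~\v{S}tefankovi\v{c}. Removing even crossings. \emph{J. Combin. Theory Ser. B} 97 (2007).

\bibitem{T} W.~T. Tutte. Toward a theory of crossing numbers. \emph{J. Combin. Theory} 8 (1970).

\end{thebibliography}

\end{document}
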